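\documentclass[10pt,a4paper,twoside]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{{\mathbb{R}^N}}
\newcommand{\n}{\nabla}
\newcommand{\irn}{\int_{\RN}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Semi-classical states on curves near saddle points]{Semi-classical
states for the Nonlinear Schr\"odinger Equation concentrating on curves
near saddle points of the potential}
\author{Claude}
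\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the problem
$$-\eps^2\Delta u+V(x)u=f(u)\qquad\hbox{in }\RN,$$
where $f$ is a $C^1$ nonlinearity of Berestycki--Lions type. Neither
uniqueness nor non-degeneracy of the ground states is assumed. We prove
that near every non-degenerate saddle point or maximum of $V$ there is,
for all small $\eps$ and all $k\le c/\eps$, a positive solution with
exactly $k$ spikes. When $k$ is of order $1/\eps$ these solutions
concentrate on a curve of positive length with two free ends. The curve
satisfies the equilibrium equation of a chain hanging in the potential $V$.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with positive standing waves of the Nonlinear
Schr\"odinger Equation in the semiclassical regime:
\begin{equation}\label{eq:main}
-\eps^2\Delta u+V(x)u=f(u)\qquad\hbox{in }\RN .
\end{equation}
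We take $N\ge2$, $u\in H^1(\RN)$ and a positive potential $V$. As
$\eps\to0$ the solutions tend to concentrate, and the basic question is on
which sets, and for which nonlinearities, this can happen.

Concentration at points was discovered by Floer and Weinstein \cite{fw} and
Oh \cite{oh}. They found \emph{spikes}, that is, solutions close to
$U((x-x_0)/\eps)$, where $x_0$ is a non-degenerate critical point of $V$ and
$U$ is a ground state of $-\Delta U+V(x_0)U=f(U)$. Their Lyapunov--Schmidt
reduction rests on the following property:
\begin{enumerate}[label=(ND), ref=(ND)]
\item\label{ND} the kernel of $-\Delta+V(x_0)-f'(U)$ is spanned by
$\partial_1U,\dots,\partial_NU$.
\end{enumerate}
It holds for powers \cite{kwong}. For other nonlinearities it is rarely
known, and already for a sum of two powers the positive solution need not
be unique \cite{ddg}.

Much work has gone into avoiding \ref{ND}. Del Pino and Felmer \cite{dpf}
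treated saddle points variationally when $f(t)/t$ is monotone. D'Avenia,
Pomponio and Ruiz \cite{dpr} removed the monotonicity, keeping the
Ambrosetti--Rabinowitz condition. Under the conditions of Berestycki and
Lions \cite{bl}, spikes were found at minima in \cite{bj,bjt} and at min-max
critical points by Byeon and Tanaka \cite{bt1}. Clusters of several spikes
exist at maxima \cite{kw} and at non-degenerate saddle points \cite{dr} when
\ref{ND} holds, and at maxima also for general $f$ \cite{bt2}. In all these
papers the number of spikes is fixed and the solutions concentrate on
critical points of $V$.

Concentration on sets of positive dimension has followed a different path.
For $f(u)=u^p$, Ambrosetti, Malchiodi and Ni \cite{amn} conjectured that it
takes place on non-degenerate closed manifolds which are stationary for a
weighted volume $\int V^\theta$. This was proved by del Pino, Kowalczyk and
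Wei \cite{dkw} for plane curves, and in \cite{wwy,msy} in higher
dimensions. These proofs use \ref{ND} for the transversal profile, they
need such a manifold to exist, and they exclude certain resonant values of
$\eps$.

Our aim is to show that a saddle point is enough to produce concentration
on a curve. This holds for general $f$, without symmetry, and for all small
$\eps$. The curves are of a different kind from those of \cite{amn}: they
are arcs with free ends, along which about $1/\eps$ spikes are lined up. The
potential pulls the spikes away from the saddle point, and their mutual
attraction holds them together.

We write $F(t)=\int_0^tf$ and assume:
\begin{enumerate}[label=(f\arabic*), ref=(f\arabic*)]
\setcounter{enumi}{-1}
\item\label{f0} $f\in C^1([0,+\infty))$;
\item\label{f1} $f(t)=O(t^{1+\sigma})$ as $t\to0$, for some $\sigma\in(0,1]$;
\item\label{f2} $f(t)/t^p\to0$ as $t\to+\infty$, for some $p>1$, with
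$p<\frac{N+2}{N-2}$ if $N\ge3$;
\item\label{f3} $F(t_0)>t_0^2/2$ for some $t_0>0$.
\end{enumerate}
These are the usual Berestycki--Lions conditions for $C^1$ nonlinearities,
except that \ref{f1} is slightly stronger than $f(t)=o(t)$. We denote by
$\cS$ the set of positive radial least energy solutions of
\begin{equation}\label{eq:limit}
-\Delta U+U=f(U)\qquad\hbox{in }\RN .
\end{equation}
On the potential we assume:
\begin{enumerate}[label=(V\arabic*), ref=(V\arabic*)]
\setcounter{enumi}{-1}
\item\label{V0} $V$ is continuous and $0<V_1\le V\le V_2$ in $\RN$;
\item\label{V1} $V(0)=1$, $V$ is $C^2$ near $0$, and $0$ is a non-degenerate
critical point which is not a local minimum.
\end{enumerate}
Let $A=D^2V(0)$. Its lowest eigenvalue $a_1$ is negative, and we call $E$
the corresponding eigenspace, which may have any dimension.

Our main results are the next two theorems.

\begin{theorem}\label{teo1}
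Assume \ref{f0}--\ref{f3}, \ref{V0}, \ref{V1}, and let $0<\delta<1/10$.
There exist $\kappa_0,C,c>0$ such that, whenever $\eps>0$ and $k\ge1$ is an
integer with $\kappa:=k\eps\le\kappa_0$, problem \eqref{eq:main} has a
positive solution $u_{\eps,k}$ with exactly $k$ local maximum points.
Moreover, there are points $x_1,\dots,x_k\in B(0,C\kappa|\log\kappa|)$,
ground states $U_1,\dots,U_k\in\cS$ and a unit vector $\omega\in E$ such that
\[
\Big|u_{\eps,k}(x)-\sum_{j=1}^kU_j\Big(\frac{x-x_j}{\eps}\Big)\Big|\le\delta,
\qquad
u_{\eps,k}(x)\le C\exp\Big(-\frac c\eps\min_j|x-x_j|\Big)
\]
for all $x\in\RN$, and, for $1\le i\le k-1$,
\begin{equation}\label{eq:spacing}
|x_{i+1}-x_i-\eps D_i\,\omega|\le\delta\eps D_i,\qquad\hbox{where }
D_i:=\log\frac{1}{\eps^2\,i(k-i)}.
\end{equation}
\end{theorem}

\begin{theorem}\label{teo2}
The number $\kappa_0$ and the solutions of Theorem \ref{teo1} can be chosen
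so that the following holds. Let $0<\kappa<\kappa_0$, $\eps_n\to0$,
$k_n\eps_n\to\kappa$ and $u_n=u_{\eps_n,k_n}$. After passing to a
subsequence, there is an embedded $C^1$ arc $\Gamma$, parametrized by
arclength as $\gamma:[0,L]\to\RN$, such that:
\begin{enumerate}[label=\alph*), ref=\alph*)]
\item $|L-L_\kappa|\le\delta L_\kappa$, where
$L_\kappa=2\kappa(1+|\log\kappa|)$, and the sets $\{x_1,\dots,x_{k_n}\}$
converge to $\Gamma$ in the Hausdorff distance;
\item $\eps_n^{1-N}u_n^2\,dx\rightharpoonup\rho\,\mathcal H^1|_\Gamma$ as
measures, where $\rho$ is bounded and positive a.e.;
\item there is a Lipschitz function $T$, positive in $(0,L)$, with
\begin{equation}\label{eq:chain}
(T\gamma')'=\tfrac12\,\rho\,\n V(\gamma),\qquad T(0)=T(L)=0,
\end{equation}
and, almost everywhere,
\[
(1-\delta)\min_{U\in\cS}\irn U^2\ \le\ \rho\,|\log T|\ \le\
(1+\delta)\max_{U\in\cS}\irn U^2 ;
\]
\item at both ends of $\Gamma$ we have $\n V\ne0$, and $\Gamma$ is
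orthogonal to the level set of $V$.
\end{enumerate}
\end{theorem}

Equation \eqref{eq:chain} describes a chain with tension $T$ and density
$\rho/2$ at rest in the potential $V$. An arc with free ends is never
stationary for $\int V^\theta$. Hence stationarity in the sense of
\cite{amn} is not necessary for concentration on a curve, even when
$f(u)=u^p$. Theorem \ref{teo1} also gives at least
$\lfloor\kappa_0/\eps\rfloor$ positive solutions. The results of
\cite{dpr,bt1,dr,bt2} correspond to fixed $k$, where the arc shrinks to the
critical point; some of them allow degenerate critical points, which we do
not treat.

The closest earlier constructions concern power nonlinearities. For $N=1$,
solutions with about $1/\eps$ oscillations were studied by Felmer and
Torres \cite{ft}. Long rows of spikes appear in Malchiodi's entire
solutions \cite{mal}, on segments joining two boundary points in a Neumann
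problem \cite{amw}, and on large circles in \cite{wy,dwy}. A geometric
analogue, with symmetry, is due to Butscher and Mazzeo \cite{bm}. The picture
of spikes joined by links under tension comes from these works. To our
knowledge, Theorem \ref{teo2} is new for $N\ge2$ even for powers.

The proof has three ingredients. First, a finite dimensional reduction can
be made for every $f$ as above. The kernel in \ref{ND} has at most one
extra dimension, and the reduced energy has a minimum in that direction.
(Reductions without \ref{ND} were used for a single spike, under other
hypotheses, in \cite{dancer,cl}.) Second, we do not expand the energy,
since the errors would add up over $1/\eps$ spikes whose profiles are not
under fine control. We use instead an identity for the total force on the
first $i$ spikes, in which their mutual interactions cancel exactly. Third,
we use a min-max argument which maximizes in the lengths of the links and
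minimizes in their directions. The spectral gap of an averaging operator
shows that the resulting point is free of constraints.

Section \ref{sec:prel} contains the study of the limit problem and the
reduction. In Section \ref{sec:minmax} we find a critical point of the
reduced energy; the key estimate is Proposition \ref{fund}. Section
\ref{sec:asym} completes the proofs of both theorems. A topological lemma
and some comments on the hypotheses are left to Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prel}

We set $f(t)=0$ for $t<0$, so that $f\in C^1(\R)$. We work in
$X=H^1(\RN)\cap C_0(\RN)$, where $C_0$ is the space of continuous functions
vanishing at infinity, and $\langle\cdot,\cdot\rangle$ is the $L^2$ product.
After rescaling, \eqref{eq:main} reads
\begin{equation}\label{eq:resc}
-\Delta u+V(\eps x)u=f(u).
\end{equation}
Its energy $I_\eps(u)=\irn\big(\frac12|\n u|^2+\frac12V(\eps x)u^2-F(u)\big)$
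is of class $C^2$ on $X$.

The small parameter is $\kappa=k\eps\ge\eps$. The symbol $o(1)$ denotes a
quantity which tends to $0$ as $\kappa\to0$, uniformly in $\eps$, $k$, the
indices and the configuration of the spikes. The constants $C,c>0$ are
uniform in the same sense, and $a\asymp b$ means $cb\le a\le Cb$.

\subsection{The limit problem}

Let $\Phi$ be the energy of \eqref{eq:limit}, let $m$ be its value on $\cS$,
and let
\[
\cP(u)=\irn\Big(\frac{N-2}2|\n u|^2+\frac N2u^2-NF(u)\Big).
\]
We use the following known facts.
\begin{enumerate}[label=(S\arabic*), ref=(S\arabic*)]
\item\label{S1} $\cS$ is not empty \cite{bl,bgk}. It is compact in
$H^1(\RN)$ \cite{bj,bjt}, and hence in $X$. Solutions of \eqref{eq:limit}
satisfy $\cP=0$, and $\Phi(u)\ge m$ whenever $u\ne0$ and $\cP(u)=0$
\cite{jt}.
\item\label{S2} A positive radial solution $U\in X$ has $U'(r)<0$ for $r>0$
\cite{gnn,ln}. It is $O(e^{-\beta r})$ for every $\beta<1$, and
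$\irn f(U)e^{x_1}>0$.
\item\label{S3} For such $U$, the kernel of $L_U=-\Delta+1-f'(U)$ is spanned
by $\partial_1U,\dots,\partial_NU$ and by its radial elements. This follows
from $U'<0$ by expansion in spherical harmonics, see \cite[Chapter 4]{am}.
\end{enumerate}
To check the last claim in \ref{S2}, let $\mathcal I$ be the spherical mean
of $e^{x_1}$. The function
$\mathcal W(r)=\int_{B(0,r)}f(U)\mathcal I
=|\partial B(0,r)|(U\mathcal I'-U'\mathcal I)$
is positive and satisfies $|\mathcal W'|\le CU^\sigma\mathcal W$ for $r\ge1$.
So it has a positive limit.

By uniqueness for ODEs, the radial part of $\ker L_U$ is either trivial or
spanned by a function $Y_U$ with $Y_U(0)=1$. We distinguish two cases.

\smallskip\noindent{\bf Case A:} some $U\in\cS$ has trivial radial kernel.

\noindent{\bf Case B:} every $U\in\cS$ has a radial kernel element $Y_U$.
\smallskip

In Case B the functions $f'(U)$ are uniformly bounded, so all the $Y_U$ are
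positive on a fixed ball $B(0,r)$ with $r<1$. We fix a nonzero, radially
non-increasing function $\zeta\in C_c^\infty(B(0,r))$ and set
$\cZ={\rm span}\{\zeta,\partial_1\zeta,\dots,\partial_N\zeta\}$. The next
result is our substitute for \ref{ND}.

\begin{proposition}\label{pr:curve}
Assume Case B and let $\delta>0$. There are an interval $J=[s_-,s_+]$ and
$C^1$ maps $s\mapsto U_s\in X$, $s\mapsto b(s)\in\R$, defined near $J$, such
that $U_s$ is radial and, for $s\in J$:
\begin{enumerate}[label=(\roman*), ref=(\roman*)]
\item\label{c1} $-\Delta U_s+U_s-f(U_s)=b(s)\zeta$,
$\langle U_s,\zeta\rangle=s$, and $\dist_X(U_s,\cS)<\delta$;
\item\label{c2} $b(s_-)<0<b(s_+)$;
\item\label{c3} if $\phi$ is bounded, $L_{U_s}\phi\in\cZ$ and
$\phi\perp\cZ$, then $\phi=0$;
\item\label{c4} $\irn\n\zeta\cdot\n U_s>0$ and
$q(s):=\irn(f(U_s)+b(s)\zeta)e^{x_1}>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
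Take $U\in\cS$. Then $\irn\n\zeta\cdot\n U>0$ and
$\langle Y_U,\zeta\rangle>0$. Suppose that $\phi$ is bounded,
$\phi\perp\cZ$ and $L_U\phi=b\zeta+\lambda\cdot\n\zeta$. Then $\phi$ decays
exponentially. Testing with $\n U$ and $Y_U$ gives $\lambda=0$ and $b=0$.
By \ref{S3} and $\phi\perp\cZ$ we get $\phi=0$. So \ref{c3} holds at every
point of $\cS$.

After applying $(-\Delta+1)^{-1}$, the operator $L_U$ becomes a compact
perturbation of the identity in $X$, and also in $C_0$. By the implicit
function theorem, the radial solutions $(u,b)$ of
$-\Delta u+u-f(u)=b\zeta$ near $(U,0)$ form a $C^1$ curve parametrized by
$s=\langle u,\zeta\rangle$. We start from one point of $\cS$ and continue
this curve in both directions as long as it remains in $\cS$. Since $\cS$
is compact, we obtain a maximal compact interval $[s',s'']$, possibly a
point, with $U_s\in\cS$ for $s\in[s',s'']$. The curve is defined on a
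neighborhood of this interval. The function $\mathcal E(s)=\Phi(U_s)$
satisfies $\mathcal E'=b$.

We claim that $\mathcal E\ge m$ near $s''$. Let $U=U_{s''}$. Since
$\partial_1U$ changes sign, the first eigenvalue of $L_U$ is negative.
Subtracting a multiple of $Y_U$ from its eigenfunction, we find a radial
$\phi\in X$ with
\[
\langle\phi,\zeta\rangle=0,\qquad\Phi''(U)[\phi,\phi]<0 .
\]
Now $\cP'(U)=2\Delta U\ne0$, so $\{\cP=0\}$ is a $C^1$ hypersurface near
$U$. If $\phi$ were tangent to it, there would be a curve $U+t\phi+o(t)$ in
$\{\cP=0\}$. Along it
$\Phi=m+\frac{t^2}2\Phi''(U)[\phi,\phi]+o(t^2)<m$, against \ref{S1}. Hence
$\cP'(U)\phi\neq0$. So for $s$ near $s''$ there is a small $t$ with
$\cP(U_s+t\phi)=0$. Since $\Phi'(U_s)\phi=b(s)\langle\zeta,\phi\rangle=0$,
and $\Phi''[\phi,\phi]<0$ near $U$, we obtain
$m\le\Phi(U_s+t\phi)\le\mathcal E(s)$. This proves the claim.

If $\mathcal E\equiv m$ on a right neighborhood of $s''$, then $b=0$ and
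$U_s\in\cS$ there, against maximality. Therefore $\mathcal E>m$ at points
to the right of $s''$ and arbitrarily close to it. By the mean value
theorem there are points $s_+>s''$, arbitrarily close to $s''$, with
$b(s_+)>0$. In the same way we find $s_-<s'$ with $b(s_-)<0$.

By the maximum principle, $|U_s|\le C_\beta e^{-\beta|x|}$ uniformly in $s$,
for each $\beta<1$. So $q$ is continuous, by \ref{f1}. Properties \ref{c3},
\ref{c4} and $\dist_X(U_s,\cS)<\delta$ hold on $[s',s'']$ and are open
conditions. They hold on $J$ if $s_\pm$ are close enough to $[s',s'']$.
\end{proof}

From now on we write the argument in Case B. In Case A we take any
nonzero, radially non-increasing $\zeta\in C_c^\infty(B(0,1))$, we set
$\cZ={\rm span}\{\partial_1\zeta,\dots,\partial_N\zeta\}$, and we replace
$U_s$ by the non-degenerate ground state. Then \ref{c3} and \ref{c4} hold
with $b=0$. Everything below applies after deleting the variables $s_j$, the
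multipliers $b_j$ and the constraints $\langle u,\zeta_j\rangle=s_j$.

\subsection{The reduced problem}

We choose coordinates in which $A={\rm diag}(a_1,\dots,a_N)$, and we set
\[
\Lambda=k|\log\kappa|,\qquad t_i=\frac{i(k-i)}{k^2},\qquad\hbox{so that }
D_i=2|\log\kappa|+|\log t_i| .
\]
Let $\eta\in(0,1/20)$; its value will be fixed in Section
\ref{sec:minmax}. We call $\xi=(\xi_1,\dots,\xi_k)\in(\RN)^k$ a
\emph{chain} if $\xi_{i+1}-\xi_i=d_i\omega_i$ with $|\omega_i|=1$, and
\begin{equation}\label{eq:block}
\xi_1\in[-6\Lambda,6\Lambda]^N,\qquad \tfrac12D_i\le d_i\le2D_i,\qquad
\omega_i\cdot\omega\ge\cos\eta\quad(1\le i\le k-1)
\end{equation}
for some unit vector $\omega\in E$. Note that $\sum_i|\log t_i|\le2k$ and
$|D_{i\pm1}-D_i|\le\log2$. So, for small $\kappa$, every chain satisfies
\begin{equation}\label{eq:geom}
\begin{gathered}
|\log\kappa|\le d_i\le4|\log\eps|,\qquad \sum_id_i\le5\Lambda,\qquad
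d_{i\pm1}\ge\tfrac15d_i,\\
|\xi_l-\xi_j|\ge(\xi_l-\xi_j)\cdot\omega\ge\cos\eta\sum_{j\le n<l}d_n
\qquad(j<l).
\end{gathered}
\end{equation}
In particular $\eps|\xi_j|\le C\kappa|\log\kappa|=o(1)$. We write
$\zeta_j=\zeta(\cdot-\xi_j)$ and $\varrho(x)=\min_j|x-\xi_j|$. By
\eqref{eq:geom}, for each $\beta>0$,
\begin{equation}\label{eq:sum}
\sum_je^{-\beta|x-\xi_j|}\le C_\beta(1+\varrho(x))e^{-\beta\varrho(x)} .
\end{equation}
In the rest of the paper
\[
\beta=1-\sigma/100,\qquad\beta'=1-\sigma/50 .
\]

\begin{proposition}\label{pr:red}
Let $\kappa$ be small. For every chain $\xi$ and every $s\in J^k$ there are
$u=u(\xi,s)\in X$ and $r_j=b_j\zeta_j+\lambda_j\cdot\n\zeta_j$ such that
\begin{equation}\label{eq:proj}
-\Delta u+V(\eps x)u-f(u)=\sum_jr_j,\qquad
\langle u,\zeta_j\rangle=s_j,\qquad\langle u,\n\zeta_j\rangle=0,
\end{equation}
and the following properties hold.
\begin{enumerate}[label=\alph*), ref=\alph*)]
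\item\label{ra} With $\bar u=\sum_jU_{s_j}(\cdot-\xi_j)$, we have
$\|u-\bar u\|_\infty+\max_j(|b_j-b(s_j)|+|\lambda_j|)=o(1)$.
\item\label{rb} $|u|+|\n u|\le Ce^{-c\varrho}$ in $\RN$. There is a fixed
$r_1>0$ such that $V$ is $C^2$ on $\overline{B(0,2r_1)}$ and
$|u|+|\n u|\le Ce^{-\beta\varrho}$ in $B(0,2r_1/\eps)$.
\item\label{rc} $W(\xi,s)=I_\eps(u(\xi,s))$ is of class $C^1$ on a
neighborhood of this set of parameters, and
\begin{equation}\label{eq:grad}
\partial_{s_j}W=b_j,\qquad\n_{\xi_j}W=-\irn r_j\n u .
\end{equation}
If $(\xi,s)$ is a critical point of $W$, then $u$ solves \eqref{eq:resc}.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1:} the linear problem. Given $h\in C_0$ and $y_j\in\R^{N+1}$, we
look for $\phi\in C_0$ and $(\tilde b_j,\lambda_j)$ with
\begin{gather*}
-\Delta\phi+V(\eps x)\phi-f'(\bar u)\phi
=h+\sum_j(\tilde b_j\zeta_j+\lambda_j\cdot\n\zeta_j),\\
(\langle\phi,\zeta_j\rangle,\langle\phi,\n\zeta_j\rangle)=y_j .
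\end{gather*}
We claim that there is a unique solution, and that
\begin{equation}\label{eq:lin}
\|\phi\|_\infty+\max_j(|\tilde b_j|+|\lambda_j|)
\le C\big(\|h\|_\infty+\max_j|y_j|\big).
\end{equation}
Since $f'(\bar u)\in C_0$, the problem is Fredholm of index zero, and it
suffices to prove \eqref{eq:lin}. Suppose that, along a sequence with
$\kappa\to0$, the left-hand side equals $1$ while $\|h\|_\infty$ and
$\max|y_j|$ tend to $0$. Fix $R>1$ with $|f'(\bar u)|\le V_1/2$ in
$\{\varrho\ge R\}$. By the maximum principle in that set, there is an index
$j$ with
\[
\sup_{B(\xi_j,R)}|\phi|+|\tilde b_j|+|\lambda_j|\ge\tfrac14 .
\]
We translate by $\xi_j$ and pass to the limit along a subsequence. The other
spikes go to infinity, the potential tends to $1$, and $s_j\to s\in J$. We
obtain a bounded $\phi\ne0$ with $L_{U_s}\phi\in\cZ$ and $\phi\perp\cZ$.
This contradicts Proposition \ref{pr:curve}\,\ref{c3}.

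{\bf Step 2:} existence. For $u=\bar u+\phi$ and $\tilde b_j=b_j-b(s_j)$,
problem \eqref{eq:proj} is the linear problem above with $y_j=o(1)$ and
\[
h=\Big[f(\bar u)-\sum_jf(U_{s_j}(\cdot-\xi_j))+(1-V(\eps x))\bar u\Big]
+\big[f(\bar u+\phi)-f(\bar u)-f'(\bar u)\phi\big].
\]
The first bracket is $o(1)$ in $L^\infty$, by \eqref{eq:geom} and
\eqref{eq:sum}. The second has small Lipschitz constant on a small fixed
ball of $C_0$, because $f'$ is locally uniformly continuous. The contraction
principle gives a unique solution in that ball, and it satisfies \ref{ra}.

{\bf Step 3:} decay. Fix $\beta_1\in(\beta,1)$. Take $r_0>0$ such that $V$ is
$C^2$ and $V\ge(1+\beta_1^2)/2$ on $\overline{B(0,r_0)}$. For $R$ large and
$\kappa$ small, in $\{\varrho\ge R\}$ we have
$|f(u)|\le\frac12\min\{V_1,1-\beta_1^2\}|u|$ and $r_j=0$. In that set we
compare $\pm u$ with $C\sum_je^{-c|x-\xi_j|}$, where $c^2=V_1/2$. By
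\eqref{eq:sum}, this gives the first bound for $u$, with a smaller $c$. In
particular $|u|\le Ce^{-c_1/\eps}$ on $\partial B(0,r_0/\eps)$, for some
$c_1>0$. In $B(0,r_0/\eps)\cap\{\varrho\ge R\}$ we then compare $\pm u$ with
\[
C\sum_je^{-\beta_1|x-\xi_j|}+Ce^{-c_1/\eps}.
\]
If $r_1<\min\{c_1,r_0\}/3$, then $e^{-c_1/\eps}\le e^{-\varrho}$ in
$B(0,2r_1/\eps+1)$, and the second bound follows. Local elliptic estimates
give the bounds on $\n u$. Thus \ref{rb} holds and $u\in X$.

{\bf Step 4:} differentiability. The previous steps also apply to parameters
close to the given ones. By \ref{ra}, estimate \eqref{eq:lin} remains true
with $f'(u)$ in place of $f'(\bar u)$. The implicit function theorem in $X$
and the uniqueness in Step 2 show that $u$ is a $C^1$ function of $(\xi,s)$.
If $\dot u$ is its derivative in a parameter, the corresponding derivative
of $W$ is $\sum_j\langle r_j,\dot u\rangle$. Differentiating the constraints
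in \eqref{eq:proj} we obtain \eqref{eq:grad}.

At a critical point $b_j=0$, and then
$\big(\irn\n u\otimes\n\zeta_j\big)\lambda_j=0$. This matrix equals
$\frac1N\big(\irn\n\zeta\cdot\n U_{s_j}\big)\,{\rm Id}+o(1)$. Hence
$\lambda_j=0$, by Proposition \ref{pr:curve}\,\ref{c4}.
\end{proof}

\section{The min-max argument}\label{sec:minmax}

In this section we find a critical point of $W$. We first describe the
forces which act on the spikes.

Fix $\chi\in C_c^\infty(B(0,2r_1))$ with $0\le\chi\le1$ and $\chi=1$ on
$B(0,r_1)$. Let $w=\chi(\eps x)u$, and let
$\Omega_j=\{x:|x-\xi_j|=\varrho(x)\}$ be the Voronoi cell of $\xi_j$. We
define
\[
M_j=\int_{\Omega_j}w^2,\qquad
\cF_j=\frac\eps2\int_{\Omega_j}w^2\,\n V(\eps x),\qquad
Q_i=\sum_{j\le i}\cF_j .
\]
By Proposition \ref{pr:red}, $M_j=\irn U_{s_j}^2+o(1)\asymp1$ and
$\cF_j=\frac\eps2M_j(\n V(\eps\xi_j)+O(\eps))$. Since $|\xi_j|\le C\Lambda$,
$\eps\Lambda\to0$ and $\Lambda\to\infty$, this gives
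\begin{equation}\label{eq:F}
\cF_j=\frac{\eps^2}2M_j\big(A\xi_j+o(1)\Lambda\big).
\end{equation}

The key estimate says that the first $i$ spikes are subject to the total
pull of the potential and to the tension of the $i$-th link only.

\begin{proposition}\label{fund}
For every chain $\xi$ and every $s\in J^k$,
\[
\sum_{j\le k}\n_{\xi_j}W=Q_k+O(e^{-c/\eps}),\qquad
\sum_{j\le i}\n_{\xi_j}W=Q_i-P_i\quad(1\le i\le k-1),
\]
where $P_i=\tau_i(\omega_i+o(1))$, $\tau_i>0$ and
$\log\tau_i=-(1+o(1))d_i$.
\end{proposition}

We postpone its proof to Subsection \ref{ss:fund}. We also need a
topological lemma, proved in the Appendix. Let $\cC$ be a non-empty compact
subset of a smooth manifold, defined by finitely many smooth inequalities
$\varphi_\alpha\ge0$. Assume that at each point the active constraints have
linearly independent differentials. A tangent vector $Z$ at a point of $\cC$
is \emph{admissible} if $d\varphi_\alpha[Z]\ge0$ for every active
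constraint. The same terminology applies to a product $\cB\subset\R^n$ of
$n\ge1$ non-degenerate compact intervals.

\begin{lemma}\label{le:saddle}
If $W$ is $C^1$ near $\cC\times\cB$, there is a point
$(p,y)\in\cC\times\cB$ such that $\partial_pW[Z]\ge0$ and
$\partial_yW[Z']\le0$ for all admissible vectors $Z$ at $p$ and $Z'$ at $y$.
\end{lemma}

These are the first order conditions for a minimum in $\cC$ and a maximum
in $\cB$. We can now prove the main result of this section.

\begin{theorem}\label{th:crit}
For a suitable $\eta$ and all small $\kappa$, the function $W$ has a
critical point $(\xi,s)$, where $\xi$ is a chain and $s\in J^k$. Moreover,
there is a unit vector $\omega_*\in E$ such that, for $1\le i\le k-1$,
\begin{equation}\label{eq:out}
d_i=(1+o(1))D_i,\qquad\omega_i=\omega_*+o(1),\qquad
Q_i\cdot\omega_*\asymp\kappa^2t_i|\log\kappa| .
\end{equation}
\end{theorem}

\begin{proof}
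We use $\xi_1$, $d_i$, $\omega_i$, $s_j$ as variables, together with the
unit vector $\omega\in E$ in \eqref{eq:block}, on which $W$ does not depend.
They range over the set given by \eqref{eq:block} and $s\in J^k$. This set
is a product $\cC\times\cB$, where:
\begin{itemize}
\item $\cB$ contains the lengths $d_i$ and the coordinates $\xi_1^\alpha$
with $a_\alpha<0$;
\item $\cC$ contains $\omega$, the directions $\omega_i$, the $s_j$, and the
coordinates $\xi_1^\alpha$ with $a_\alpha>0$.
\end{itemize}
We take the point given by Lemma \ref{le:saddle} and show that all the
derivatives of $W$ vanish there.

\medskip\noindent{\bf Step 1:} the variables $s_j$ and $\xi_1$.

If $s_j=s_\pm$, then $\pm\partial_{s_j}W=\pm b(s_\pm)+o(1)>0$. This violates
the minimum condition. Hence $s_j$ is interior and $\partial_{s_j}W=0$.

In the present variables, the derivative with respect to $\xi_1$ is
$\sum_j\n_{\xi_j}W$. Suppose that $\xi_1^\alpha=\pm6\Lambda$. Then
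$\pm\xi_j^\alpha\ge\Lambda$ for all $j$, by \eqref{eq:geom}. By \eqref{eq:F}
and Proposition \ref{fund}, the derivative in $\xi_1^\alpha$ has the sign of
$\pm a_\alpha$. This violates the minimum condition if $a_\alpha>0$ and the
maximum condition if $a_\alpha<0$. Therefore
\begin{equation}\label{eq:total}
\sum_j\n_{\xi_j}W=0,\qquad Q_k=O(e^{-c/\eps}).
\end{equation}
If $k=1$ the proof is finished, so let $k\ge2$. By \eqref{eq:total}, the
derivative of $W$ with respect to the link $d_i\omega_i$ is
\begin{equation}\label{eq:link}
\sum_{j>i}\n_{\xi_j}W=P_i-Q_i .
\end{equation}

\medskip\noindent{\bf Step 2:} a formula for $Q_i$.

Let $\mu_i=\sum_{j\le i}M_j$. For $1\le i,n\le k-1$ we define
\[
R_{in}=\frac{\mu_{\min\{i,n\}}(\mu_k-\mu_{\max\{i,n\}})}{\mu_k},\qquad
\Theta_i=\sum_nR_{in}d_n,
\]
\[
K_{in}=\frac{R_{in}d_n}{\Theta_i},\qquad
\pi_i=\frac{d_i\Theta_i}{\sum_nd_n\Theta_n}.
\]
Since $M_j\asymp1$, we have $ck\,t_it_n\le R_{in}\le Ck\,t_i$. Moreover
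$\sum_nt_nd_n\asymp\sum_nd_n\asymp\Lambda$, by \eqref{eq:geom}. It follows
that
\begin{equation}\label{eq:K}
\Theta_i\asymp k\,t_i\Lambda,\qquad\pi_n\asymp\frac{t_nd_n}{\Lambda},\qquad
c\,\pi_n\le K_{in}\le C\frac{d_n}{\Lambda},
\end{equation}
with constants independent of $\eta$. We have the identities
\begin{gather*}
Q_i=\frac1{\mu_k}\sum_{j\le i<l}(M_l\cF_j-M_j\cF_l)+\frac{\mu_i}{\mu_k}Q_k,\\
\frac1{\mu_k}\sum_{j\le i<l}M_jM_l(\xi_l-\xi_j)=\sum_nR_{in}d_n\omega_n .
\end{gather*}
We insert \eqref{eq:F} and \eqref{eq:total} in the first one. The error is
$o(1)\eps^2kt_i\Lambda=o(1)\eps^2\Theta_i$. Hence
\begin{equation}\label{eq:Q}
Q_i=\tfrac12|a_1|\eps^2\Theta_i\Big(\hat A\sum_nK_{in}\omega_n+o(1)\Big),
\qquad\hat A:=A/a_1 .
\end{equation}
The symmetric matrix $\hat A$ is the identity on $E$, and
$\hat A\le(1-c)\,{\rm Id}$ on $E^\perp$. Since $\sum_nK_{in}=1$ and
$|\omega_n-\omega|\le\eta$,
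\[
p_i:=\omega_i\cdot\hat A\sum_nK_{in}\omega_n=1+O(\eta).
\]
We take $\eta$ so small that $\frac12\le p_i\le2$.

\medskip\noindent{\bf Step 3:} the lengths.

By \eqref{eq:link}, $\partial_{d_i}W=\omega_i\cdot P_i-\omega_i\cdot Q_i$. The
first term is $e^{-(1+o(1))d_i}$. For the second, \eqref{eq:K} and
\eqref{eq:Q} give
\[
\omega_i\cdot Q_i\asymp\eps^2\Theta_i\asymp\kappa^2t_i|\log\kappa|
=e^{-D_i}|\log\kappa| .
\]
So it is $e^{-(1+o(1))D_i}$, because $D_i\ge2|\log\kappa|$. Thus
$\partial_{d_i}W>0$ if $d_i=D_i/2$, and $\partial_{d_i}W<0$ if $d_i=2D_i$.
Both contradict the maximum condition. Therefore $\partial_{d_i}W=0$ and
$d_i=(1+o(1))D_i$. This equation also determines $\tau_i$, and we find
\begin{equation}\label{eq:PQ}
P_i-Q_i=\tfrac12|a_1|\eps^2\Theta_i
\Big(p_i\omega_i-\hat A\sum_nK_{in}\omega_n+o(1)\Big).
\end{equation}

\medskip\noindent{\bf Step 4:} the directions are almost equal.

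Let $\Pi$ be the orthogonal projection onto $E$, and let $\omega_*$ be the
unit vector in the direction of $\Pi\sum_n\pi_n\omega_n$. This last vector
has norm at most $1$, and its product with $\omega$ is at least $\cos\eta$.
Hence $\omega_*\cdot\omega\ge\cos\eta$. It follows that the variation of
$\omega_i$ alone in the direction $\omega_*-(\omega_*\cdot\omega_i)\omega_i$
is admissible. Since $(P_i-Q_i)\cdot\omega_i=0$, the minimum condition gives
$(P_i-Q_i)\cdot\omega_*\ge0$. By \eqref{eq:PQ},
\[
p_i\,\omega_i\cdot\omega_*\ge\sum_nK_{in}\,\omega_n\cdot\omega_*-o(1).
\]
Put $z_i=\omega_i-\omega_*$ and $(Kz)_i=\sum_nK_{in}z_n$. Then
$|z_i|\le2\eta$, $z_i\cdot\omega_*=-\frac12|z_i|^2$, and
\[
p_i=1-\tfrac12|z_i|^2+(Kz)_i\cdot\omega_*+z_i\cdot\hat A(Kz)_i .
\]
So the last inequality reads
$\frac12(1+p_i)|z_i|^2\le z_i\cdot\hat A(Kz)_i+o(1)$, and therefore
\begin{equation}\label{eq:z}
(1-C\eta)|z_i|^2\le z_i\cdot\hat A(Kz)_i+o(1).
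\end{equation}

We now use the norm $\|z\|_\pi^2=\sum_i\pi_i|z_i|^2$. The matrix $(R_{in})$
is symmetric and positive definite: it is the Green matrix of the Dirichlet
form $\sum_{j=1}^k(y_j-y_{j-1})^2/M_j$, $y_0=y_k=0$. So $K$ is self-adjoint
and non-negative on $\ell^2(\pi)$, and it fixes the constants. By
\eqref{eq:K} we can write $K_{in}=c\pi_n+(1-c)K'_{in}$, where $K'$ is a
stochastic matrix which preserves $\pi$. Hence $0\le K\le1-c$ on the
sequences of mean zero.

Let $\bar z=\sum_i\pi_iz_i$. Using $\hat A\le{\rm Id}$ and $K\ge0$ on
$z-\bar z$, we get
\begin{align*}
\sum_i\pi_i\,z_i\cdot\hat A(Kz)_i
&\le\bar z\cdot\hat A\bar z+(1-c)\|z-\bar z\|_\pi^2\\
&\le(1-c)\|z\|_\pi^2+c\,|\Pi\bar z|^2 .
\end{align*}
By the choice of $\omega_*$, the vector $\Pi\bar z$ is parallel to
$\omega_*$. Thus
$|\Pi\bar z|=|\bar z\cdot\omega_*|=\frac12\|z\|_\pi^2\le\eta\|z\|_\pi$. We
multiply \eqref{eq:z} by $\pi_i$ and sum:
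\[
(c-C\eta-\eta^2)\|z\|_\pi^2\le o(1).
\]
Here $c$ and $C$ do not depend on $\eta$. We now fix $\eta$ so that the
coefficient is positive and $C\eta\le\frac12$ in \eqref{eq:z}. Then
$\|z\|_\pi=o(1)$.

Next, by \eqref{eq:K} and H\"older's inequality,
\[
|(Kz)_i|\le C\sum_n\frac{d_n}\Lambda|z_n|
\le C\Big(\sum_n\frac{d_n}\Lambda t_n|z_n|^3\Big)^{1/3}
\Big(\sum_n\frac{d_n}\Lambda t_n^{-1/2}\Big)^{2/3}.
\]
The first sum is at most $C\|z\|_\pi^2$. The second is bounded, since
$d_n/\Lambda\le C(1+|\log t_n|)/k$. So $(Kz)_i=o(1)$, and \eqref{eq:z} gives
$z_i=o(1)$ uniformly in $i$. Together with Step 3 and \eqref{eq:Q}, this
proves \eqref{eq:out}.

\medskip\noindent{\bf Step 5:} the derivatives in the directions vanish.

This is clear if $\omega_i\cdot\omega>\cos\eta$ for all $i$. Otherwise,
Step 4 gives $\omega_*\cdot\omega=\cos\eta+o(1)$. The vector
$Z_0=\omega_*-(\omega_*\cdot\omega)\omega$ is tangent at $\omega$ to the unit
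sphere of $E$, and
\[
Z_0\cdot\omega_i=\sin^2\eta+o(1)>0\qquad\hbox{for all }i .
\]
So \emph{any} variation of $(\omega_1,\dots,\omega_{k-1})$ becomes admissible
if we also vary $\omega$ by a large positive multiple of $Z_0$. Since $W$
does not depend on $\omega$, its derivative along every such variation is
non-negative, and hence zero. This completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{fund}}\label{ss:fund}

The function $w$ has compact support, and
\[
-\Delta w+V(\eps x)w-f(w)=\sum_jr_j+h ,
\]
where $h$ is supported in $\{r_1\le\eps|x|\le2r_1\}$. By Proposition
\ref{pr:red}\,\ref{rb}, $|w|+|\n w|+|h|\le Ce^{-\beta\varrho}$ in $\RN$. In
particular $\irn|h||\n w|=O(e^{-c/\eps})$. We multiply the equation by
$\n w$, integrate over $\RN$ and use \eqref{eq:grad}. This gives the first
formula of the proposition.

Now fix $i\le k-1$. We set $\Omega=\Omega_1\cup\dots\cup\Omega_i$,
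$d=d_i$ and $v=V(\eps\xi_i)=1+o(1)$. Let $G$ be the decaying fundamental
solution of $-\Delta+v$, and let
\[
g=-\Delta w+vw=g^0+g^1,\qquad g^0=f(w)+\sum_jr_j,\qquad
g^1=(v-V(\eps x))w+h .
\]
Then $w=G*g$. Since $\n G$ is odd,
\[
\int_\Omega g\,\n w=\int_\Omega\int_{\Omega^c}g(x)\n G(x-y)g(y)\,dy\,dx .
\]
This is the cancellation of the forces internal to $\Omega$. On the other
hand, by \eqref{eq:grad} and the divergence theorem,
\[
\int_\Omega g\,\n w=-\sum_{j\le i}\n_{\xi_j}W+Q_i
+\int_{\partial\Omega}\Big(F(w)+\frac{v-V(\eps x)}2w^2\Big)\mathbf n
+O(e^{-c/\eps}),
\]
where $\mathbf n$ is the outer normal. Therefore the second formula holds
with
\begin{equation}\label{eq:P}
P_i=\sum_{j\le i<l}(\mathcal A_{jl}-\mathcal A'_{jl})+O(e^{-c/\eps}),
\end{equation}
where
\begin{align*}
\mathcal A_{jl}&=\int_{\Omega_j}\int_{\Omega_l}g(x)\n G(x-y)g(y)\,dy\,dx,\\
\mathcal A'_{jl}&=\int_{\Omega_j\cap\Omega_l}
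\Big(F(w)+\frac{v-V(\eps x)}2w^2\Big)\mathbf n\,d\mathcal H^{N-1}.
\end{align*}

We call a term \emph{negligible} if it is $O(e^{-(1+\sigma/10)d})$. By
\eqref{eq:geom}, $\eps\le e^{-d/4}$, so $O(e^{-c/\eps})$ is negligible. By
\ref{f1} and the location of the support of $h$,
\begin{equation}\label{eq:g}
|g^0|\le Ce^{-(1+\sigma/2)\varrho},\qquad
|g^1|+|v-V(\eps x)||w|\le C\min\{1,\eps|x-\xi_i|\}e^{-\beta\varrho}.
\end{equation}
Put $\psi_j(x)=(1+|x-\xi_j|)e^{-\beta|x-\xi_j|}$, and let $H_{jl}$ be the
bisecting hyperplane of $\xi_j$ and $\xi_l$, which contains
$\Omega_j\cap\Omega_l$. Since $\beta'<\beta<\sqrt v$, the integral
$\irn|\n G|e^{\beta'|x|}$ is bounded. The triangle inequality then gives
\begin{equation}\label{eq:conv}
\iint\psi_j(x)|\n G(x-y)|\psi_l(y)\,dx\,dy
+\int_{H_{jl}}\psi_j^2\,d\mathcal H^{N-1}\le Ce^{-\beta'|\xi_j-\xi_l|}.
\end{equation}

\medskip\noindent{\bf Step 1:} the pairs $(j,l)\ne(i,i+1)$.

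For these pairs, \eqref{eq:geom} gives
$|\xi_l-\xi_j|\ge\cos\eta\,(\frac65d+l-j-2)$. At most $n$ of them have
$l-j=n$. Moreover $\frac65\beta'\cos\eta>\frac{11}{10}$. By \eqref{eq:g} and
\eqref{eq:conv}, their total contribution to \eqref{eq:P} is
$O(e^{-11d/10})$, which is negligible.

\medskip\noindent{\bf Step 2:} the small terms of the pair $(i,i+1)$.

In $\Omega_i\cup\Omega_{i+1}$ we have $|x-\xi_i|\le d+\varrho$. So the terms
which contain $g^1$ or $v-V$ are bounded by
$C\eps d\,e^{-\beta'd}\le Ce^{-11d/10}$. On $\Omega_i\cap\Omega_{i+1}$ we have
$\varrho\ge d/2$, and hence $|F(w)|\le Ce^{-\sigma\beta d/2}\psi_i^2$. By
\eqref{eq:conv}, this term is negligible too.

\medskip\noindent{\bf Step 3:} the main term.

What remains is
\[
\int_{\Omega_i-\xi_i}\int_{\Omega_{i+1}-\xi_{i+1}}
g^0(\xi_i+x)\,\n G(x-y-d\omega_i)\,g^0(\xi_{i+1}+y)\,dy\,dx .
\]
By \eqref{eq:g} and \eqref{eq:conv}, the region $|x|+|y|>d/2$ contributes
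$O(e^{-(\beta'+\sigma/4)d})$, which is negligible. For the other region we
use that $G(r)$ and $-G'(r)/\sqrt v$ are both asymptotic to
$c_vr^{-(N-1)/2}e^{-\sqrt vr}$ as $r\to\infty$, uniformly for $v$ near $1$.
For $|x|+|y|\le d/2$ this gives
\[
\frac{|\n G(x-y-d\omega_i)|}{G(d)}\le Ce^{(1+\sigma/4)(|x|+|y|)},
\]
and, for $x,y$ in bounded sets,
\[
\frac{\n G(x-y-d\omega_i)}{G(d)}=e^{\omega_i\cdot(x-y)}\omega_i+o(1).
\]
Moreover $g^0(\xi_j+\cdot)=f(U_{s_j})+b(s_j)\zeta+o(1)$ on bounded sets, by
Proposition \ref{pr:red}\,\ref{ra}, and the translated cells exhaust $\RN$.
By \eqref{eq:g} and dominated convergence, the integral over this region is
\[
G(d)\big(q(s_i)q(s_{i+1})\,\omega_i+o(1)\big).
\]
Since $\log G(d)=-(1+o(1))d$, negligible terms are $o(1)G(d)$. Finally, $q$ is
continuous and positive on $J$. The proposition follows with
$\tau_i=q(s_i)q(s_{i+1})G(d)$.\qed

\section{Asymptotic behavior}\label{sec:asym}

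We apply the construction with $\delta$ replaced, in Proposition
\ref{pr:curve}, by a sufficiently small $\delta'>0$. Let $(\xi,s)$ be given
by Theorem \ref{th:crit}, and set
\[
u=u(\xi,s),\qquad u_{\eps,k}(x)=u(x/\eps),\qquad x_j=\eps\xi_j .
\]

\begin{proof}[Proof of Theorem \ref{teo1}]
By Proposition \ref{pr:red}\,\ref{rc}, $u$ solves \eqref{eq:resc}. Testing
with its negative part we get $u\ge0$, and then $u>0$ by the strong maximum
principle. We choose $U_j\in\cS$ within distance $\delta'$ of $U_{s_j}$. The
two pointwise estimates follow from Proposition \ref{pr:red} and the uniform
decay of the profiles. Estimate \eqref{eq:spacing}, with $\omega=\omega_*$,
follows from \eqref{eq:out}.

It remains to count the maxima. For $R$ large and fixed, $\Delta u>0$ in
$\{\varrho>R-1\}$, so $u$ has no local maximum there. Take any sequence with
$\kappa\to0$, and any choice of indices $j$. Along a subsequence,
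$u(\cdot+\xi_j)\to U_s$ in $C^2_{loc}$ for some $s\in J$, and $b(s)=0$ because
$b_j=0$. So $U_s$ is a positive radial solution of \eqref{eq:limit}. By
\ref{S2}, $U_s'(r)<0$ for $r>0$. Also $U_s''(0)<0$, since otherwise $U_s$
would be constant by uniqueness for ODEs. Hence, for small $\kappa$, $u$ has
exactly one critical point in each ball $B(\xi_j,R)$, and it is a maximum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo2}]
We take $\kappa_0$ so small that the terms $o(1)$ in \eqref{eq:out}, in
Proposition \ref{fund} and in the formula for $M_j$ are at most $\delta'$.
Now $\kappa$ is fixed, and all limits are taken as $n\to\infty$, along a
subsequence. We omit the index $n$ from $\eps$ and $k$, and we assume
$\omega_*\to\omega$.

\medskip\noindent{\bf Step 1:} the limit set.

By \eqref{eq:out}, the polygons with vertices $x_1,\dots,x_k$ are graphs with
slope $O(\delta')$ over the line $\R\omega$. Their sides have length at most
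$4\eps|\log\eps|\to0$, and
\[
\eps\sum_iD_i\to\kappa\int_0^1\log\frac1{\kappa^2t(1-t)}\,dt=L_\kappa .
\]
So the polygons, and their sets of vertices, converge to a Lipschitz graph
\[
\Gamma=\{t\omega+\varphi(t):t\in[t_-,t_+]\},\qquad\varphi(t)\in\omega^\perp .
\]
Its length is $L=(1+O(\delta'))L_\kappa$, which proves a). We orient $\Gamma$
so that $\gamma'\cdot\omega>0$.

The sum $\eps\sum_{j\le i}D_j$ tends to $0$ if $i/k\to0$, and the same
happens at the other end. Consequently,
\begin{equation}\label{eq:int}
\hbox{if }x_{i}\to\gamma(l)\hbox{ with }0<l<L,\hbox{ then }\liminf t_i>0 .
\end{equation}

\medskip\noindent{\bf Step 2:} the limit equation.

Consider the stress tensor
\[
S_n=\eps^{1-N}\Big[\Big(\frac{\eps^2}2|\n u_n|^2+\frac12Vu_n^2-F(u_n)\Big)
{\rm Id}-\eps^2\n u_n\otimes\n u_n\Big].
\]
By \eqref{eq:main}, ${\rm div}\,S_n=\frac12\eps^{1-N}u_n^2\n V$ in
$B(0,r_1)$. By Proposition \ref{pr:red}\,\ref{rb}, both $|S_n|$ and
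$\eps^{1-N}u_n^2$ are bounded by $C\eps^{1-N}\sum_je^{-c|x-x_j|/\eps}$. Each
term of this bound has integral $C\eps$, and the numbers $x_j\cdot\omega$
are at least $\eps$ apart. Hence
\[
\eps^{1-N}u_n^2\,dx\rightharpoonup\rho\,\mathcal H^1|_\Gamma,\qquad
S_n\,dx\rightharpoonup\Sigma\,\mathcal H^1|_\Gamma ,
\]
where $\rho$ is bounded and $\Sigma$ is a bounded symmetric matrix. For
every vector field $Z$ of class $C^1$ near $\Gamma$,
\begin{equation}\label{eq:weak}
\int_\Gamma\Sigma:DZ\,d\mathcal H^1
=-\frac12\int_\Gamma\rho\,Z\cdot\n V\,d\mathcal H^1 .
\end{equation}

Write $t=x\cdot\omega$. Let $\psi$ be a smooth function of $t$, and take
$e\in\RN$, $e'\in\omega^\perp$. We use in \eqref{eq:weak} the field
$Z=\psi(t)\,\big(e'\cdot(x-\varphi_\nu(t))\big)\,e$, where $\varphi_\nu$ are
mollifications of $\varphi$. As $\nu\to\infty$ we obtain
\[
\int_\Gamma\psi\;e\cdot\Sigma\big(e'-(e'\cdot\varphi')\omega\big)\,
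d\mathcal H^1=0 .
\]
The vectors $e'-(e'\cdot\varphi')\omega$ span the normal space to $\Gamma$.
Since $\Sigma$ is symmetric, $\Sigma=T\,\gamma'\otimes\gamma'$ a.e.\ for
some scalar function $T$. Next we take $Z=\psi(t)e$, where $\psi$ need not
vanish at $t_\pm$. This gives, for a.e.\ $l$,
\begin{equation}\label{eq:Qlim}
T\gamma'(l)=Q(l):=\frac12\int_0^l\rho\,\n V(\gamma),\qquad\hbox{and}\quad
Q(L)=0 .
\end{equation}

\medskip\noindent{\bf Step 3:} the tension and the density.

The limit measure has no atoms. Therefore $Q_i\to Q(l)$ whenever
$x_i\to\gamma(l)$. By \eqref{eq:out} and \eqref{eq:int},
$Q(l)\cdot\omega>0$ for $0<l<L$. So $T=|Q|$ is Lipschitz and positive in
$(0,L)$, and $\gamma'=Q/|Q|$ is continuous there. This proves
\eqref{eq:chain}.

At a critical point $Q_i=P_i$, so $d_i=(1+O(\delta'))\,\big|\log|Q_i|\big|$.
Hence, near an interior point $\gamma(l)$, consecutive spikes are at
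distance $(1+O(\delta'))\,\eps|\log T(l)|$. Each of them carries a mass
$\eps M_j$ of the measure $\eps^{1-N}u_n^2\,dx$, and
$M_j=\irn U_j^2+O(\delta')$. This yields the bounds on $\rho|\log T|$, and
completes b) and c).

\medskip\noindent{\bf Step 4:} the ends.

By \eqref{eq:out}, $|\cF_1|=|Q_1|\ge c\,\eps\kappa|\log\kappa|$. Since
$\cF_1=\frac\eps2M_1(\n V(x_1)+O(\eps))$, we get $\n V(\gamma(0))\ne0$. By
\eqref{eq:Qlim}, as $l\to0$,
\[
\gamma'(l)=\frac{Q(l)}{|Q(l)|}\to
\frac{\n V(\gamma(0))}{|\n V(\gamma(0))|}.
\]
The other end is treated in the same way, using $\cF_k=Q_k-Q_{k-1}$,
\eqref{eq:total} and $Q(L)=0$. Thus $\gamma\in C^1([0,L])$ and d) holds.
\end{proof}

\section{Appendix}\label{sec:app}

We first prove Lemma \ref{le:saddle}, by a retraction argument in the spirit
of Wa\.zewski's principle. Then we comment on the hypotheses.

\begin{proof}[Proof of Lemma \ref{le:saddle}]
Suppose that the conclusion fails. Then at each point of $\cC\times\cB$ there
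are admissible vectors $Z$, $Z'$ with $dW[(Z,-Z')]<0$. The active constraints
have independent differentials. So, after a small perturbation, $Z$ and $Z'$
increase all of them strictly. These conditions on the vector $(Z,-Z')$ are
convex, and they persist at nearby points.

A partition of unity gives a smooth vector field near $\cC\times\cB$ with the
following properties. It points strictly inwards through the faces of $\cC$,
it points strictly outwards through the faces of $\cB$, and $W$ decreases
along it at a rate bounded away from zero.

A trajectory which starts in $\cC\times\cB$ must then reach
$\cC\times\partial\cB$ in finite time, and it leaves $\cC\times\cB$
immediately afterwards. Hence the first hitting point depends continuously
on the initial point. Fix $p\in\cC$, and assign to $y\in\cB$ the second
component of the hitting point of $(p,y)$. This is a retraction of $\cB$
onto $\partial\cB$, which contradicts Brouwer's theorem.
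\end{proof}

\bigskip\noindent{\bf 1. Condition \ref{V1}.} Local minima have to be
excluded. Multiplying \eqref{eq:chain} by $\gamma$ and integrating, we get
\[
\int_0^L\rho\;\gamma\cdot\n V(\gamma)=-2\int_0^LT<0 .
\]
This is impossible near a non-degenerate minimum at $0$, where
$x\cdot\n V\ge0$. So a non-degenerate critical point has arcs as in Theorem
\ref{teo2} in each of its neighborhoods if and only if it is not a local
minimum. We do not know what happens at a general degenerate saddle point,
nor how far the arcs can be continued as $\kappa$ grows. We also make no
claim on the uniqueness of $\Gamma$ for a given $\kappa$.

\bigskip\noindent{\bf 2. Conditions on $f$.} Hypotheses \ref{f2} and
\ref{f3} enter only through \ref{S1}. The exponent $\sigma$ in \ref{f1} is
needed for the constants $q(s)$ to be finite and positive, and for the
direction of the tension in Proposition \ref{fund}. Whether $f(t)=o(t)$
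suffices is left open.

\end{document}
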